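\documentclass[oneside,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\V{\mathbb{V}}
\def\bQ{\overline{\mathbb{Q}}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\bs{\backslash}
\def\ot{\otimes}
\def\vp{\varphi}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\SO{\mathrm{SO}}
\def\GSO{\mathrm{GSO}}
\def\SU{\mathrm{SU}}
\def\AJ{\mathrm{AJ}}
\def\CH{\mathrm{CH}}
\def\Pic{\mathrm{Pic}}
\def\Jac{\mathrm{Jac}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
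\def\Heeg{\mathrm{Heeg}}
\def\Sel{\mathrm{Sel}}
\def\res{\mathrm{res}}
\def\pr{\mathrm{pr}}

\begin{document}

\title[Non-generic endoscopic lifts and Heegner points]{Shimura curves on Siegel modular threefolds and Heegner points related to non-generic endoscopic lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize{\bf Abstract.-}
A non-holomorphic endoscopic lift of newforms $f$ of weight 2 and $g$ of weight 4 places the abelian variety of $f$ in the intermediate Jacobian of a Siegel modular threefold. When the lift is not generic, no algebraic correspondence is known to account for this. We prove that the Abel--Jacobi images of Shimura curves in these non-generic parts are nevertheless algebraic points, and that they span exactly the same space as Heegner divisors do. The same holds $\ell$-adically. The Selmer classes so obtained for an elliptic curve over $\Q$ vanish unless its analytic rank is one. In analytic rank one, under a natural local condition, they span its Mordell--Weil group tensored with $\Q_\ell$. This settles the case of a question of Weissauer which was left open by Sweeting.
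}

\section{Introduction}

Let $S=\Gamma\bs\mathbb{H}_2$ be the Siegel modular threefold for a neat congruence subgroup $\Gamma$ of $\Sp_2(\Q)\subset\GL_4(\Q)$. Elliptic modular forms of weight 2 occur in $H^{2,1}(S)$ through endoscopy. Okazaki and Yamauchi \cite{OY} worked out an instance of this, matching five generic endoscopic lifts with the third cohomology of Klein's cubic threefold. On the cubic the forms of weight 2 are present for a geometric reason, since they are carried by the Abel--Jacobi images of lines. On a general $S$ the curves at our disposal are Shimura curves. Weissauer \cite{We1} asked whether they produce interesting Selmer classes for elliptic curves (we follow the formulation in Section 1 of \cite{Sw}). In this paper we answer this question.

We first recall the lifts. Let $B$ be an indefinite quaternion algebra over $\Q$. Let $f,g$ be newforms of weights $2,4$ with the same character, whose automorphic representations have Jacquet--Langlands transfers $\pi_f^B,\pi_g^B$. The following facts are due to Roberts \cite{Ro} and Weissauer \cite{We2} (see also Section 1 of \cite{Sw}).
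\begin{itemize}
\item The $\theta$-lift $\Pi_B(f,g)=\Theta(\pi_f^B\boxtimes\pi_g^B)$ from $\GSO(B)$ is an irreducible cuspidal representation of $\GSp_2(\A)$. It is generic exactly at the places where $B$ splits. At infinity it is the discrete series with Blattner parameter $(3,-1)$.
\item Every weak endoscopic lift which contributes to $H^{2,1}$ is of this form.
\item The finite part of $\Pi_B(f,g)$ occurs in $H^*_c$ and $H^*$ of the Siegel Shimura variety only in degree 3, and only through the cusp forms in $\Pi_B(f,g)$. The attached Galois representation is a Tate twist of that of $f$.
\end{itemize}
For fixed $B$, the set of these finite parts is stable under ${\rm Aut}(\C)$ and under twists of finite order. Hence it cuts out a rational Hodge structure
\[
\cE_B(S)\subset H^3_c(S,\Q),
\]
which is pure of weight 3 and injects into $H^3(S,\Q)$.

If $B={\rm M}_2(\Q)$, Lemma \cite{Le} and Sweeting \cite{Sw} showed that the products of two modular curves in $S$ give algebraic correspondences between $\cE_B(S)$ and modular Jacobians. Sweeting deduced that Weissauer's construction then gives nothing beyond Heegner points. She also proved that these correspondences vanish on $\cE_B(S)$ if $B$ is a division algebra. In that case she constructed Hodge classes in their place, whose algebraicity is open, and she asked whether Shimura curves now give new Selmer classes. Without a correspondence it is not even clear that their Abel--Jacobi images are algebraic points.

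From now on $B$ is a division algebra. By a \emph{Shimura curve} in $S$ we mean a component of a locus of abelian surfaces with multiplication by an indefinite quaternion algebra. This algebra is unrelated to $B$ and may be split. Let $z$ be a rational linear combination of Shimura curves whose class in $H^4(S,\Q)$ is zero. Let $A$ be an abelian variety over $\bQ$ and let
\[
u:H^1(A,\Q)(-1)\longrightarrow\cE_B(S)
\]
be a morphism of Hodge structures. The Abel--Jacobi map gives a point
\[
\AJ(z,u)\in A(\C)\ot\Q,
\]
obtained by integrating the non-holomorphic classes $u(H^{1,0}(A))$ over a 3-chain with boundary $z$.

We compare these points with Heegner points. Let $B^1$ be the norm one group of $B$, and let $X=B^1(\Q)\bs(\mathbb{H}_1\times B^1(\A_f))/U'$ with $U'$ neat. An imaginary quadratic field $F\subset B$ has a fixed point $\tau_F\in\mathbb{H}_1$. We call the sum of the finitely many points $[\tau_F,a]$, $a\in F^1(\A_f)$, a \emph{Heegner divisor}. Let $\xi$ be the multiple of degree one of the canonical class of $X$. We denote by $\Heeg_B(A)\subset A(\bQ)\ot\Q$ the span of the points $\phi(y-\deg(y)\xi)$, for all $X$, all Heegner divisors $y$ on $X$, and all homomorphisms $\phi:\Jac(X)\to A$.

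\begin{theorem}\label{main}
As $\Gamma$, $z$ and $u$ vary, the points $\AJ(z,u)$ span exactly $\Heeg_B(A)$. In particular, each of them lies in $A(\bQ)\ot\Q$.
\end{theorem}

Next let $\ell$ be a prime and $k$ a sufficiently large number field. If $u:H^1(A,\Q_\ell)(-1)\to\cE_B(S)\ot\Q_\ell$ is any $\Gal(\bQ/k)$-equivariant map, the $\ell$-adic Abel--Jacobi map gives a class $\AJ_\ell(z,u)\in H^1(k,V_\ell A)$. We regard $A(\bQ)\ot\Q_\ell$ as a subspace of $\varinjlim_kH^1(k,V_\ell A)$ by Kummer theory.

\begin{theorem}\label{ladic}
As $\Gamma$, $z$, $k$ and $u$ vary, the classes $\AJ_\ell(z,u)$ span exactly $\Heeg_B(A)\ot\Q_\ell$.
\end{theorem}

For an elliptic curve $E$ over $\Q$, let $\Sel_B(E)\subset H^1(\Q,V_\ell E)$ be the span of the corestrictions of the classes $\AJ_\ell(z,u)$ with $A=E$. It contains all the classes which come from such cycles and maps defined over $\Q$ on a canonical model. Combining the two theorems with the Gross--Zagier formula, we obtain the answer to Weissauer's question.

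\begin{theorem}\label{selmer}
$($i$)$ We have $\Sel_B(E)\subset E(\Q)\ot\Q_\ell$. Moreover $\Sel_B(E)=0$ unless $L(s,E)$ has a simple zero at $s=1$.

\medskip\noindent
$($ii$)$ Suppose that $L(s,E)$ has a simple zero at $s=1$, and that the automorphic representation of $E$ is square integrable at the primes ramified in $B$. Then $\Sel_B(E)=E(\Q)\ot\Q_\ell$, which is of dimension one. A generator of $E(\Q)\ot\Q$ is a linear combination of points $\AJ(z,u)$.
\end{theorem}

The proof runs as follows. We map $S$ to a Hermitian modular fourfold $Y$ for $\SU(2,2)$, and we extend $\cE_B(S)$ to $Y$ by theta series. The fourfold also contains infinitely many quaternionic Siegel threefolds $T$ attached to $B$. On each of them the extended classes are supported on products of two curves, so there we do have correspondences. It remains to move a cycle from $S$ to some $T$ while keeping it homologically trivial. We find a Hecke operator at a good prime $p$ which makes every compact Shimura curve homologically trivial, whatever the level is away from $p$. We then choose $T$ through a given curve and $p$-adically so close to $S$ that this operator produces the same cycle in $Y$, whether it is applied on $S$ or on $T$.

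The idea of obtaining classes by restriction from a larger Shimura variety is taken from Ichino--Prasanna \cite{IP} and Sweeting \cite{Sw}. Our theta kernel is that of Kudla and Millson \cite{KM1}, \cite{KM2}. Points defined by Hodge classes which are not known to be algebraic were studied, for Kuga--Sato varieties, by Bertolini, Darmon and Prasanna \cite{BDP}.

\begin{remark}
We do not prove the Hodge or Tate conjecture for Sweeting's classes. The algebraicity of the points $\AJ(z,u)$ would follow from the Hodge conjecture, and we obtain it without that conjecture. Their identification with Heegner points would not be a formal consequence of it.
\end{remark}

In Section 2 we study Shimura curves on the threefolds $S$ and $T$. In Section 3 we construct the classes on $Y$. The three theorems are proved in Section 4, and Section 5 contains some complements. Cohomology, Picard and Chow groups have rational coefficients unless otherwise indicated.

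\section{Shimura curves and their Abel--Jacobi images.}

Let $z$ be a 1-cycle on a smooth quasi-projective variety $Z$. Suppose first that its support $|z|$ is compact and that $z=0$ in $H_2(Z)$. The exact sequence
\[
H^2(Z)\to H^2(|z|)\to H^3(Z,|z|)\to H^3(Z)\to0
\]
and evaluation on $z$ give an extension of $H^3(Z)$ by $\Q(-1)$. If we only assume that $z=0$ in Borel--Moore homology, the same sequence with compact supports gives an extension of $H^3_c(Z)$, which depends only on the rational equivalence class of $z$. Pulling back by a morphism $u$ from $H^1(A)(-1)$ to $H^3(Z)$, resp.\ $H^3_c(Z)$, we get
\[
\AJ(z,u)\in{\rm Ext}^1_{\rm MHS}(H^1(A)(-1),\Q(-1))=A(\C)\ot\Q.
\]
The two definitions agree when both apply. We use the usual functoriality (cf.\ Section 9 of \cite{Ja}). In the first version,
\begin{equation}\label{push}
\AJ(i_*z,u)=\AJ(z,i^*u)
\end{equation}
for any morphism $i$. The second version is compatible with finite \'etale correspondences. Further, let $Z$ be a threefold and $j:X_1\times X_2\to Z$ a morphism from a product of smooth projective curves. Then, with the appropriate choice of sign,
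\begin{equation}\label{gysin}
\AJ(z,j_*\pr_1^*\phi^*)=\phi(\pr_{1*}j^*z)\qquad\text{for }\phi:\Jac(X_1)\to A.
\end{equation}
All of this holds also for $\AJ_\ell$, with Galois representations in place of mixed Hodge structures.

Let $D$ be an indefinite quaternion algebra over $\Q$, and let $H$ be the unitary group of a non-degenerate Hermitian $D$-module $V$ of rank two. Let $\Lambda$ be the space of self-adjoint $D$-linear endomorphisms of $V$ of trace zero. It has the quadratic form $q(s)=s^2$ of signature $(3,2)$, and $H={\rm Spin}(\Lambda)$. Let $\cD$ be the symmetric domain of $H$. For a neat open compact subgroup $U\subset H(\A_f)$ put
\[
S_U(H)=H(\Q)\bs(\cD\times H(\A_f))/U.
\]
This variety is connected by strong approximation. We call it a \emph{threefold of type $D$}. The Siegel threefolds are those of type ${\rm M}_2(\Q)$. Let $\omega\in\Pic(S_U(H))$ be one third of the canonical class.

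Let $P\subset\Lambda$ be a positive definite line or plane, and $H_P$ its pointwise stabilizer. Fix a Haar measure on $H_P(\A_f)$ which is rational on open compact subgroups. For $g\in H(\A_f)$, the rule $[x,l]\mapsto[x,lg]$ maps the connected Shimura variety of $H_P$ of level $H_P(\A_f)\cap gUg^{-1}$ to $S_U(H)$. We denote by $c(P,g)$ the direct image of the fundamental cycle, multiplied by the volume of this level subgroup. It is a special divisor if $\dim P=1$ and a Shimura curve if $\dim P=2$. With this normalization a Hecke operator $t$ acts by
\begin{equation}\label{hecke}
t\,c(P,g)=\sum_{k\in H(\A_f)/U}t(k)\,c(P,gk).
\end{equation}
Put $c(P)=c(P,1)$. By strong approximation for $H$ and $H_P$, the cycles $c(P)$ span the same space as the $c(P,g)$, and also as Kudla's weighted cycles $Z(\beta,\vp)$ with $\beta>0$ \cite{Ku1}.

We call an odd prime $p$ \emph{good} if $U=U_pU^p$ and $(H(\Q_p),U_p)\simeq(\Sp_2(\Q_p),\Sp_2(\Z_p))$. Write the Satake parameters in $\SO_5(\C)$ as $\{a^{\pm1},b^{\pm1},1\}$. Let $t_p$ be the spherical Hecke operator with Satake transform
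\begin{equation}\label{tp}
\hat t_p(a,b)=r(ab)\,r(a/b),\qquad r(x)=x+x^{-1}-p-p^{-1}.
\end{equation}
It has rational coefficients, is its own transpose, and does not depend on the chosen isomorphism.

\begin{lemma}\label{divisors}
For a good prime $p$, the operator $t_p$ annihilates every special divisor.
\end{lemma}
\begin{proof}
Let $P=\Q v$. As a function of $g_p$, the cycle $c(P,g)$ depends only on the $U_p$-orbit of $g_p^{-1}v$ in the quadric $\Omega=\{w\in\Lambda\ot\Q_p\mid q(w)=q(v)\}$. By (\ref{hecke}) it suffices to show that $t_p$ kills every $U_p$-invariant function of compact support on $\Omega$. This is a form of Eichler's commutation relation. We prove it by the familiar comparison of a quadric with its asymptotic cone.

Let $\|\cdot\|$ be the norm defined by the self-dual $U_p$-stable lattice. By Witt's theorem over $\Z_p$, the $U_p$-orbits in $\Omega$ are the level sets of $\|\cdot\|$. Let $e_i$ be the characteristic function of $\{\|w\|=p^i\}$. It is zero on $\Omega$ for $i\ll0$.

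On the punctured cone $q=0$, the function $\|w\|^s$ is a spherical vector in a representation induced from a character of the Siegel parabolic subgroup. Such a representation has $a/b=p$. So $t_p$ kills $\|w\|^s$ for all $s\in\C$, and hence it kills every $e_i$ on the cone. If $w\in\Omega$ has large norm, Hensel's lemma gives an isotropic vector $w_0$ with $\|k^{-1}w\|=\|k^{-1}w_0\|$ for all $k$ in the support of $t_p$. Thus $t_pe_i=0$ on $\Omega$ for $i\gg0$.

The image of $t_p$ on the span of the $e_i$ is therefore a finite-dimensional Hecke module. However, the double coset of ${\rm diag}(p,1,p^{-1},1)$ raises by one the largest index in the support of any non-zero function. Indeed its elements have operator norm $p$ on $\Lambda\ot\Q_p$, and this norm is attained on every $U_p$-orbit. Hence the image is zero.
\end{proof}

The center $\mu_2(\A_f)$ of $H(\A_f)$ acts on $S_U(H)$ and fixes every $c(P,g)$. Let $\Pic^+$ be the invariant part of $\Pic(S_U(H))$.

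\begin{prop}\label{trivial}
The space $\Pic^+$ is spanned by special divisors. If $c$ is a compact Shimura curve and $p$ is good, then $t_pc=0$ in $H_2(S_U(H))$.
\end{prop}
\begin{proof}
Bergeron, Li, Millson and M{\oe}glin proved that, on a connected Shimura variety for $\SO(3,2)$, every rational class of type $(1,1)$ is a combination of special divisors (\cite{BLMM}, Theorem 1.8 of the arXiv version). Classes invariant under $\mu_2(\A_f)$ come from congruence subgroups of $\SO(\Lambda)$, so the theorem applies to them. Since $H(\R)$ has rank two, we have $H^1(S_U(H))=0$, and so $\Pic$ injects into $H^2$. This proves the first assertion.

The cycle $t_pc$ is invariant under $\mu_2(\A_f)$. By Lemma \ref{divisors}, every line bundle therefore has degree zero on it. Its homology class is a morphism of mixed Hodge structures $H^2(S_U(H))\to\Q(-1)$. If this morphism were non-zero, it would be non-zero on the part of weight 2, which is the image of $H^2$ of a smooth compactification. By semisimplicity it would be non-zero on a Hodge class of the compactification, that is, on a divisor class. This is a contradiction.
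\end{proof}

The next lemma lets us discard the non-compact Shimura curves. A similar use of modularity, for a different set of Hirzebruch--Zagier divisors, is made in \cite{BBK}.

\begin{lemma}\label{compact}
On a Siegel threefold $S$, every Shimura curve is equal in $\CH^2(S)$ to a linear combination of compact Shimura curves.
\end{lemma}
\begin{proof}
Given a positive plane $P$, choose $v\in P$ such that $d=q(v)$ is not a square. The special divisor of $v$ is the image of a Hilbert modular surface $\Sigma$, and $c(P)$ is the image of a special divisor of $\Sigma$. Here $\Lambda$ is the sum of $\langle1\rangle$ and two hyperbolic planes. So the orthogonal complement of a positive plane is isotropic if and only if the plane represents 1. It follows that the special divisors $Z(n,\vp)$ of $\Sigma$ are compact when $n$ is not a norm from $\Q(\sqrt d)$.

Let $\lambda$ be a linear form on $\CH^1(\Sigma)$ which kills the compact special divisors. By Borcherds' theorem (\cite{Bo}, \cite{YZZ1}), the series $h(\tau)=\sum_{n\ge0}\lambda(Z(n,\vp))e^{2\pi in\tau}$ is a modular form of weight 2. We must show that $h=0$.

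After multiplying $\tau$ by a square, we may assume that $h\in M_2(\Gamma_1(N))$. Its coefficients are still supported on norms. Let $l\nmid N$ be a prime inert in $\Q(\sqrt d)$. The coefficients of $T_lh$ of index prime to $l$ vanish, and hence $T_lh=0$. If $h\ne0$, there is thus an eigenform of weight 2 with eigenvalue 0 at all these $l$. It is not an Eisenstein series, whose eigenvalues have absolute value at least $l-1$. It is not a cusp form, because a cusp form of weight 2 has no self-twist by a real quadratic field (\cite{Ri}, Section 4). Hence $h=0$.
\end{proof}

Now let $T=S_U(H)$ be of type $B$. An element $s\in\Lambda$ with $s^2=1$ splits $V$ into two orthogonal lines, and its stabilizer is $B^1\times B^1$. For small enough levels we obtain finite maps
\[
j:X_1\times X_2\longrightarrow T,
\]
where $X_1,X_2$ are compact curves of the kind used to define $\Heeg_B(A)$. We call these maps \emph{product surfaces}. Let $\cN(T)\subset H^3_c(T)$ be the sum of the spaces $j_*\pr_1^*H^1(X_1)(-1)$ over all product surfaces. It is pure of weight 3.

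Since $B$ is a division algebra, the cusps of $T$ are points. So $T$ has a smooth toroidal compactification $\overline T$ whose boundary components are rational surfaces. Hence ${\rm Gr}^W_3H^3_c(T)=H^3(\overline T)=W_3H^3(T)$, and $\cN(T)$ injects into $H^3(T)$.

We call a class $z\in\CH^2(S_U(H))$ \emph{admissible} if it vanishes in $H^4$ and has the form $z_0+\omega\cdot L$, where $z_0$ is a linear combination of compact Shimura curves and $L\in\Pic^+$.

\begin{prop}\label{typeB}
The points $\AJ(z,u)$, for threefolds $T$ of type $B$, admissible classes $z$ and morphisms $u:H^1(A)(-1)\to\cN(T)$, span $\Heeg_B(A)$.
\end{prop}
\begin{proof}
Fix a product surface and write $\Lambda=\Q s\oplus\Lambda'$. Then $\Lambda'\simeq(B,\nu\cdot{\rm Nrd})$ for some $\nu\in\Q^\times$, with $B^1\times B^1$ acting by left and right multiplication. For special cycles of codimension $n$, the pull-back formula (\cite{YZZ1}, Section 3) reads
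\begin{equation}\label{pullback}
j^*Z(\beta,\vp_0\ot\vp')=\sum_{x\in(\Q s)^n}\vp_0(x)\,Z(\beta-q(x),\vp').
\end{equation}
Here $q(x)$ is the Gram matrix of $x$. A term is zero unless its matrix is positive semi-definite, and a singular matrix contributes a cycle of lower codimension times a power of $-\omega$.

The stabilizer of a positive plane in $\Lambda'$ is a torus $F^1$ which projects isomorphically onto a torus in each factor $B^1$. A special 0-cycle is a combination of $F^1(\A_f)$-orbits, so $\pr_{1*}$ sends it to a combination of Heegner divisors. A special divisor of $X_1\times X_2$ is the image of an \'etale cover of $X_1$, on which $\omega$ is the canonical class. Also $j^*\omega$ is half the canonical class of $X_1\times X_2$. So $\pr_{1*}$ sends the product of $\omega$ with a special divisor, or with $\omega$, into $\Q\xi$. Together with Proposition \ref{trivial} this gives
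\begin{equation}\label{omega}
\pr_{1*}j^*(\omega\cdot L)\in\Q\xi\qquad(L\in\Pic^+).
\end{equation}
By semisimplicity, every $u$ is a combination of maps $j_*\pr_1^*\phi^*$. Now (\ref{gysin}) shows that $\AJ(z,u)\in\Heeg_B(A)$.

Conversely, let $y$ be the Heegner divisor of $F\subset B$ on a curve $X$, and let $\phi:\Jac(X)\to A$. Write $B=F\oplus F\epsilon$ orthogonally, so that $\epsilon^2>0$. Since ${\rm Nrd}(B^\times)=\Q^\times$, we can choose $x\in B^\times$ such that $\epsilon^2\nu\,{\rm Nrd}(x)$ is positive and is not a norm from $F$. Then $P=Fx$ is a positive plane in $\Lambda'$, and its stabilizer projects onto $F^1$ in the first factor. Its complement in $\Lambda$ is
\[
\langle1\rangle\oplus(-\epsilon^2\nu\,{\rm Nrd}(x))N_{F/\Q},
\]
which is anisotropic.

Let $\beta$ be the Gram matrix of a basis of $P$. Choose $\vp'$ so that $Z(\beta,\vp')$ is the single orbit attached to this basis, which lies over $y$. Let $\vp_0$ be the characteristic function of $(N\hat\Z s)^2$. At a sufficiently small level, $z_0=Z(\beta,\vp_0\ot\vp')$ is a combination of compact Shimura curves and $X_1$ covers $X$. For large $N$ only the term $x=0$ survives in (\ref{pullback}). So the image of $j^*z_0$ in $X$ is a non-zero multiple of $y$.

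It remains to correct $z_0$. Take a general hyperplane section $\Sigma$ of the Baily--Borel compactification, in a multiple of $\omega$. It is a smooth projective surface contained in $T$. The Lefschetz theorem for quasi-projective varieties \cite{GM} shows that $\Pic(T)$ injects into $H^2(\Sigma)$. Its image contains an ample class. By the Hodge index theorem, the pairing $(L,L')\mapsto\Sigma\cdot L\cdot L'$ on $\Pic(T)$ is therefore non-degenerate. So we can add to $z_0$ a divisor of $\Sigma$ coming from $T$ and make it numerically trivial. As in the proof of Proposition \ref{trivial}, it is then homologically trivial.

Thus $z=z_0+\omega\cdot L$ vanishes in $H^4(T)$ for some $L\in\Pic(T)$. By averaging over $\mu_2(\A_f)$ we may take $L\in\Pic^+$. By (\ref{gysin}) and (\ref{omega}), $\AJ(z,j_*\pr_1^*\phi^*)$ is a non-zero multiple of $\phi(y-\deg(y)\xi)$.
\end{proof}

\section{Construction of non-holomorphic classes on a Hermitian modular fourfold.}

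Fix an imaginary quadratic field $K=\Q(\delta)\subset B$ with $\delta^2=-e$. Write $B=K\oplus K\mathbf{j}$ orthogonally, with $\mathbf{j}^2=m>0$. Let $V=K^4$ with the skew-Hermitian form $h(x,y)=\psi(x,\overline y)$, where $\psi$ is the standard alternating form. Put $G=\SU(V)$, so that $G(\R)\simeq\SU(2,2)$. Let $Y_U$ be the connected Shimura variety of $G$ of neat level $U$.

A \emph{quaternionic structure} on $V$ is a $K$-antilinear map $J$ such that $J^2=n$ is a positive rational number and $h(x,Jy)$ is alternating. Its \emph{type} is the indefinite algebra $K\oplus KJ=(-e,n)$. Let $H_J$ be the centralizer of $J$ in $G$. It does not change if $J$ is multiplied by an element of $K^\times$.

Complex conjugation is a quaternionic structure, with centralizer $\Sp_2$. In general $h$ is real and alternating on the fixed space of $J/\sqrt n$. So $H_J(\R)$ is conjugate to $\Sp_2(\R)$ under ${\rm U}(V)(\R)$. If the type is ${\rm M}_2(\Q)$, then $H_J$ is conjugate to $\Sp_2$ under ${\rm U}(V)(\Q)$. Thus $H_J$ is one of the groups of Section 2. We denote its quadratic space by $\Lambda_J$. We have morphisms
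\[
i_J:S_{U\cap H_J(\A_f)}(H_J)\longrightarrow Y_U.
\]
Let $\res_J$ be the map on $H^3$ induced by the $i_J$ in the direct limit over all levels. In the same limit we put
\[
\cR_J=\begin{cases}\cE_B&\text{if $J$ is of type ${\rm M}_2(\Q)$},\\ \cN&\text{if $J$ is of type $B$}.\end{cases}
\]
We are going to construct one space of classes on the fourfold which restricts onto every $\cR_J$.

Let $W=B$, viewed as a left $K$-space with the Hermitian form defined by ${\rm Nrd}$. Right multiplication identifies $B^1$ with $\SU(W)$. Put $\V=V\ot_KW$. After division by $\delta$ its form is Hermitian of signature $(4,4)$. The trace of the original form makes $\V$ a symplectic space over $\Q$. We consider its Weil representation, with the usual theta distribution.

The metaplectic cover splits over $\SU(\V)(\A)$ compatibly with rational points \cite{Ku2}. By strong approximation, such a splitting is unique on each of the simply connected groups considered below. So it agrees there with the splittings coming from other dual pairs.

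At a point $\V_\R=\V_+\oplus\V_-$ of the symmetric space, the Fock model is $\C[z_1,\dots,z_4,w_1,\dots,w_4]$. The tangent space is $\Hom(\V_+,\V_-)$, with coordinates $\zeta_{\mu\alpha}$. We take the invariant 4-form of Kudla and Millson (\cite{KM1}; see also \cite{BMM})
\begin{equation}\label{KMform}
\vp_\infty=\bigwedge_{\mu=1}^4\Big(\sum_{\alpha=1}^4\zeta_{\mu\alpha}z_\alpha\Big).
\end{equation}
It is closed. Indeed the differential is a combination of $\sum z_\alpha w_\mu\zeta_{\mu\alpha}$ and $\sum\partial_{z_\alpha}\partial_{w_\mu}\overline\zeta_{\mu\alpha}$, and both kill it.

Restricting to real matrices $\zeta$ gives, up to a constant, the Fock expression of the Kudla--Millson form for the dual pair $({\rm O}(4,4),\SL_2)$. We normalize the additive character accordingly. We use two results on the latter form (\cite{KM2}; see also Theorem 1.1 of \cite{FM}).
\begin{itemize}
\item[(KM1)] It has weight 4 for $\SL_2(\R)$, and the lowering operator sends it to the differential of an invariant form.
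\item[(KM2)] For a rational quadratic space of signature $(4,4)$, the cohomology class of its theta series is a holomorphic modular form of weight 4. The constant term is a multiple of the Euler class. The $n$-th coefficient is the class of the weighted sum of the geodesic cycles $\cD_v$ of the vectors $v$ of norm $n$, where $\cD_v$ is the set of negative 4-planes orthogonal to $v$.
\end{itemize}

For a vector $\vp$ in the finite part of the Weil representation, let $\theta(\vp)$ be the theta series of $\vp_\infty\ot\vp$. We pull it back by $G\times B^1\to\SU(\V)$ to a closed 4-form on $Y_U\times X$, for sufficiently small levels. For $\eta\in H^1(X,\C)$ put
\[
\alpha(\vp,\eta)=\int_X\theta(\vp)\wedge\eta\ \in H^3(Y_U,\C).
\]
Let $\cT\subset\varinjlim_UH^3(Y_U,\C)$ be the span of these classes.

\begin{prop}\label{resB}
If $J$ is of type $B$, then $\res_J(\cT)=\cN\ot\C$.
\end{prop}
\begin{proof}
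The number $mJ^2$ is a norm from $K$, so we may rescale $J$ to have $mJ^2=1$. Then $J\ot\mathbf{j}$ is an antilinear involution of $\V$, where $\mathbf{j}$ acts on $W$ by left multiplication. Its fixed space $\V_0$ is a rational quadratic space of signature $(4,4)$, because the tensor product of two alternating forms is symmetric. We have $\V=\V_0\ot_\Q K$, and $H_J\times B^1$ maps to $\SO(\V_0)$. Thus $\theta(\vp)$ restricts on $T\times X$ to the pull-back of the series in (KM2), evaluated at the CM point $\tau_K$.

Changing $\vp$ replaces $\tau_K$ by any point of its dense $\SL_2(\Q)$-orbit. Hence $\res_J(\cT)$ is spanned by the Fourier coefficients of these series, integrated against the classes $\eta$. The Euler class gives zero, since there is no invariant 1-form on $\mathbb{H}_1$.

Let $v\in\V_0$ have positive norm. View it as a map $W^*\to V$. Its image is a non-degenerate quaternionic line $V_1$, and every such line arises in this way. The stabilizer of $v$ in $H_J\times B^1$ is a copy of $B^1\times B^1$. The first factor acts on $V_1$ and $W$ simultaneously, and the second acts on $V_1^\perp$.

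Over $\R$ we have $\V_0\ot\R=\Hom(\R^2,\R^4)$. A point of $\cD\times\mathbb{H}_1$ is a pair of complex structures on $\R^4$ and $\R^2$. With a suitable orientation of $\R^2$, it lies in $\cD_v$ if and only if $v$ is complex linear. This means that the complex structure of $\R^4$ preserves the image of $v$, and that it induces the one of $\R^2$. The intersection with $\cD_v$ is transversal. Indeed the derivative along $\cD$ of the antilinear part of $v$ has the form $M\mapsto Mx$, where $M$ runs over complex symmetric $2\times2$ matrices and $x\ne0$.

So the cycle of $v$ in $T\times X$ is finitely covered by a product surface $X_1\times X_2$, whose map to $X$ factors through $X_1$. It sends $\eta$ to a multiple of $j_*\pr_1^*\eta$. This proves $\res_J(\cT)\subset\cN\ot\C$.

Conversely, given a product surface, we take $v$ with image $V_1$ and take $X=X_1$. By Witt's theorem and strong approximation for the stabilizer of $v$, we can choose $\vp$ so that the Fourier coefficient containing $v$ consists of this cycle alone. Since $\eta$ is arbitrary, we obtain all of $\cN\ot\C$.
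\end{proof}

\begin{prop}\label{resS}
If $J$ is of type ${\rm M}_2(\Q)$, then $\res_J(\cT)=\cE_B\ot\C$.
\end{prop}
\begin{proof}
We may assume $J^2=1$. Then $\V=\Q^4\ot_\Q B$, and we have the dual pair $(\Sp_2,{\rm O}(B))$. A second copy of $B^1$ acts on $B$ by left multiplication. Letting it act on the theta series, we get a function $\alpha(\vp,\eta;b)$ of $b\in B^1(\Q)\bs B^1(\A)$ whose value at $b=1$ is $\res_J\alpha(\vp,\eta)$.

Over $\R$, the involution $(J\ot\mathbf{j})/\sqrt m$ defines a dual pair $({\rm O}(4,4),\SL_2)$, and its second member is this copy of $B^1(\R)$. By (KM1), the class $\alpha(\vp,\eta;b)$ is a holomorphic modular form of weight 4 in $b$. Since $B^1(\Q)B^1(\A_f)$ is dense in $B^1(\A)$, the space $\res_J(\cT)$ is the span of all its values. Equivalently, it is spanned by
\begin{equation}\label{lifts}
\int_{B^1(\Q)\bs B^1(\A)}\alpha(\vp,\eta;b)\,\overline{g'(b)}\,db,
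\end{equation}
where $g'$ is holomorphic of weight 4 and $\eta$ is a holomorphic or anti-holomorphic 1-form.

Let $\cA$ be the span of the restrictions to $\Sp_2(\A)$ of the forms in all the $\Pi_B(f,g)$. By definition $\cE_B\ot\C=H^3(\mathfrak{sp}_2,{\rm U}(2);\cA)$. We claim that $\cA$ is also the span of the $\theta$-lifts from $B^1\times B^1$ of the representations which are discrete series of weights $(\pm4,\pm2)$ at infinity.

The quotient of $\SO(B)(\A)$ by $\SO(B)(\Q)$ and the image of $(B^1\times B^1)(\A)$ is a compact abelian group. The finite adeles surject onto it, and its characters are quadratic characters of the spinor norm. So a theta integral over $\SO(B)$ is a finite sum of theta integrals over $B^1\times B^1$. This gives one inclusion. In the other direction, a representation of $(B^1\times B^1)(\A)$ with non-zero lift is trivial on the diagonal $\mu_2(\A)$. It occurs in the restriction of a pair of automorphic representations of $B^\times$. Their central characters agree on $\mu_2(\A)$, so after a twist the pair defines a representation of $\GSO(B)(\A)$. The integral over $B^1\times B^1$ is then a finite sum of integrals over $\SO(B)$ of quadratic twists of this representation. This proves the claim.

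In particular, the classes (\ref{lifts}) lie in $\cE_B\ot\C$. To see that they span it, we compute with joint harmonics, as Harris and Kudla do in \cite{HK}. We have
\[
\V_+=(V_+\ot W_+)\oplus(V_-\ot W_-),\qquad\V_-=(V_-\ot W_+)\oplus(V_+\ot W_-).
\]
Write $(z_1,\dots,z_4)=(x_1,x_2,y_1,y_2)$ accordingly. The group ${\rm U}(2)$ acts on $x$ and $y$ by mutually dual representations. A tangent vector of $\mathbb{H}_2\times\mathbb{H}_1$ consists of a symmetric matrix $M$ and a scalar $\sigma$, and it gives
\[
\zeta(x,y)=(Mx+\overline\sigma y,\ \sigma x+\overline My).
\]
The part of (\ref{KMform}) which contains $\sigma$ and not $\overline\sigma$ is thus
\[
(Mx)_1\wedge(Mx)_2\wedge\sigma\wedge\big(x_1(\overline My)_2-x_2(\overline My)_1\big).
\]
It has bidegree $(3,1)$ in $(x,y)$. The coefficient of the extreme weight vector $x_1^3y_2$ is $M_{11}\wedge M_{12}\wedge\sigma\wedge\overline M_{22}\ne0$. Hence the polynomials occurring in this part include the five-dimensional ${\rm U}(2)$-module generated by $x_1^3y_2$. This module is the space of joint harmonics of bidegree $(3,1)$. The same holds for the part which contains $\overline\sigma$ and not $\sigma$, with bidegree $(1,3)$.

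For $\SO(2)\times\SO(2)\subset\SL_2(\R)\times\SL_2(\R)$, these two spaces have the weights $(4,2)$ and $(4,-2)$ in some order. A weight $(k,l)$ has degree $\max(|k|,|l|)$ in the Fock model. So the weights $(4,\pm2)$ are of minimal degree in the corresponding discrete series. By Howe (\cite{Ho}, Lemmas 3.3 and 4.1), the joint harmonics of a type of minimal degree generate the whole local $\theta$-lift. An element of $\SO(B)(\Q)$ outside the identity component of $\SO(B)(\R)$ changes both signs, so the weights $(-4,\mp2)$ give nothing more. Therefore the coefficients of the differential forms (\ref{lifts}) generate $\cA$ as a module over $\mathfrak{sp}_2$.

Finally, $\cA$ is a sum of copies of two discrete series, and for each of them $H^3=\Hom_{{\rm U}(2)}(\wedge^3\mathfrak p,-)$ is one-dimensional. So the classes (\ref{lifts}) span $H^3(\mathfrak{sp}_2,{\rm U}(2);\cA)$.
\end{proof}

\begin{lemma}\label{invertible}
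Let $J$ be of type ${\rm M}_2(\Q)$ or $B$. On the part of $\cR_J$ of any fixed level, $t_p$ is invertible for almost all $p$.
\end{lemma}
\begin{proof}
In both proofs above, $\cR_J\ot\C$ was spanned by the values of holomorphic modular forms of weight 4 on a third group, namely $\SL_2$ or $B^1$. For fixed $\vp$ and $X$ these values span a quotient of $H^1(X,\C)\ot M_4^*$, where $M_4$ is the finite-dimensional space of all such forms of some level. Finitely many of these quotients suffice for a given level.

For almost all $p$, the three groups act on $\V\ot\Q_p$ as $\Sp_2\times\SL_2\times\SL_2$, through the unramified dual pair $(\Sp_2,{\rm O}(2,2))$, and $\vp_p$ is spherical. By Rallis \cite{Ra}, Hecke operators of the two members with the same Satake transform in $(a,b)$ act on $\vp_p$ in the same way. The adjoint parameters of the two factors $\SL_2$ are $ab$ and $a/b$. By (\ref{tp}), the eigenvalues of $t_p$ are therefore of the form $r(x)r(x')$, where $x$ comes from $H^1(X)$ and $x'$ from $M_4$. By Deligne's bound these parameters have absolute value 1, except that $|x'|=p^{\pm3}$ for Eisenstein series. The roots of $r$ are $p^{\pm1}$, so no eigenvalue is zero.
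\end{proof}

Let $\cM_U$ be the set of $\alpha\in W_3H^3(Y_U)$ such that $\res_J\alpha\in\cR_J$ for every $J$ of type ${\rm M}_2(\Q)$ or $B$. It is a polarizable Hodge structure of weight 3. We arrive at the result of this section.

\begin{theorem}\label{extension}
For every $J$ of type ${\rm M}_2(\Q)$ or $B$, the map $\res_J:\varinjlim_U\cM_U\to\cR_J$ is surjective.
\end{theorem}
\begin{proof}
Define $\cM'_U\subset H^3(Y_U)$ by the same conditions, without $W_3$. It is a mixed Hodge substructure. By Propositions \ref{resB} and \ref{resS}, $\cT$ lies in $\varinjlim\cM'_U\ot\C$, and so $\varinjlim\cM'_U$ surjects onto $\cR_J$. Since $\cR_J$ is pure of weight 3, the assertion follows from the strictness of the weight filtration.
\end{proof}

\section{A comparison of $S$ and $T$}

In this section we move cycles between threefolds of the two types inside $Y_U$.

\begin{lemma}\label{move}
Let $J$ be a quaternionic structure and $P\subset\Lambda_J$ a positive plane. Let $D'$ be ${\rm M}_2(\Q)$ or $B$. Let $p$ be a prime at which $D'$ splits, such that $U=U_pU^p$ and $p$ is good for $U\cap H_J(\A_f)$. Then there are a quaternionic structure $J'$ of type $D'$ and a positive plane $P'\subset\Lambda_{J'}$, with the same stabilizer as $P$, such that $p$ is good for $U\cap H_{J'}(\A_f)$ and
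\[
i_{J*}\big(t_p\,c(P)\big)=i_{J'*}\big(t_p\,c(P')\big)
\]
as cycles on $Y_U$.
\end{lemma}
\begin{proof}
Let $n=J^2$. For $s\in P$ put $J_s=(1+\delta s)J$. Then
\[
J_s^2=(1+\delta s)(1-\delta s)J^2=n(1+e\,q(s))>0.
\]
Since $s$ is self-adjoint and commutes with $J$, we have $h(sx,Jx)=h(x,Jsx)=-h(sx,Jx)$. So $h(x,J_sy)$ is alternating, and $J_s$ is a quaternionic structure.

Suppose $s\ne0$, and let $s'\in P$ be non-zero and orthogonal to $s$, so that $ss'=-s's$. Then $s$ and $(1+\delta s)s'$ are self-adjoint, have trace zero, and commute with $J_s$. They anticommute and have positive squares. Hence they span a positive plane $P_s\subset\Lambda_{J_s}$. For $s=0$ put $P_s=P$. An element of $G$ commutes with $J_s$ and $P_s$ if and only if it commutes with $J$ and $P$. So $P_s$ has the same stabilizer $H_P$, and we use the same Haar measure for both planes.

Write $D'=(-e,n')$ with $n'>0$. The structure $J_s$ is of type $D'$ if
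\begin{equation}\label{quadric}
n'N_{K/\Q}(\lambda)-ne\,q(s)=n
\end{equation}
for some $\lambda\in K$. The left hand side is a quadratic form of signature $(2,2)$ on $K\oplus P$. By the Hasse--Minkowski theorem, the quadric (\ref{quadric}) has a rational point, and so it satisfies weak approximation. Both $(-e,n)$ and $(-e,n')$ split at $p$, so it has a $\Q_p$-point with $s=0$. Thus there are rational solutions with $s$ as small as we like $p$-adically.

For such $s$ put
\[
\gamma=\exp\Big(\frac14\log\frac{1+\delta s}{1-\delta s}\Big).
\]
The exponent lies in $\Q_p\delta s$, which is contained in the Lie algebra of $G(\Q_p)$. Hence $\gamma\in G(\Q_p)$, and $\gamma\to1$ as $s\to0$. Since $J$ anticommutes with $\delta s$,
\[
\gamma J\gamma^{-1}=\gamma^2J=(1+e\,q(s))^{-1/2}J_s.
\]
Therefore $H_{J_s}(\Q_p)=\gamma H_J(\Q_p)\gamma^{-1}$. Once $\gamma\in U_p$, conjugation by $\gamma$ carries $U_p\cap H_J(\Q_p)$ to $U_p\cap H_{J_s}(\Q_p)$. So $p$ is good for the latter group, and the two operators $t_p$ correspond.

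Let $k_1,\dots,k_N\in H_J(\Q_p)$ represent the cosets in the support of $t_p$. By (\ref{hecke}),
\[
t_p\,c(P)=\sum_it_p(k_i)\,c(P,k_i),\qquad t_p\,c(P_s)=\sum_it_p(k_i)\,c(P_s,\gamma k_i\gamma^{-1}).
\]
The image of $c(P,k)$ in $Y_U$, including its multiplicity, depends only on the subgroup $H_P\subset G$ and the coset $kU$. For $s$ small enough we have $\gamma k_i\gamma^{-1}\in k_iU_p$ for all $i$. The two sums then agree term by term on $Y_U$, and we take $J'=J_s$ and $P'=P_s$.
\end{proof}

\begin{prop}\label{transfer}
Let $J$ be of type ${\rm M}_2(\Q)$ or $B$, and let $D'$ be either of these algebras. Let $z$ be an admissible class on a threefold $S_{U_0}(H_J)$, and let $u$ be a morphism from $H^1(A)(-1)$ to the part of $\cR_J$ of level $U_0$. Then $\AJ(z,u)$ is a rational linear combination of points $\AJ(z',u')$ on threefolds attached to structures $J'$ of type $D'$. Here each $z'$ is a homologically trivial combination of compact Shimura curves, and each $u'$ takes values in $\cR_{J'}$.
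\end{prop}
\begin{proof}
By Theorem \ref{extension} there is a neat level $U$, with $U\cap H_J(\A_f)\subset U_0$, such that $\res_J(\cM_U)$ contains the part of $\cR_J$ of level $U_0$. By Lemma \ref{invertible} we can choose $p$ such that $t_p$ is invertible on this part. We may also assume that $p$ is good for $U_0$ and satisfies the hypotheses of Lemma \ref{move}. Put $u_1=t_p^{-1}u$. By semisimplicity, $u_1=\res_J\circ\tilde u$ for a morphism $\tilde u:H^1(A)(-1)\to\cM_U$.

Write $z=z_0+\omega\cdot L$. We have $t_p(\omega\cdot L)=\omega\cdot t_pL=0$ by Lemma \ref{divisors} and Proposition \ref{trivial}. Hence
\[
\AJ(z,u)=\AJ(t_pz,u_1)=\AJ(t_pz_0,u_1).
\]
Pulling back to the level $U\cap H_J(\A_f)$ only multiplies this point by the degree of the covering. So $\AJ(z,u)$ is a linear combination of points $\AJ(t_pc(P),u_1)$ at that level, with $c(P)$ compact.

For each $P$ take $J'$ and $P'$ as in Lemma \ref{move}. The curve $c(P')$ is compact, since $P'$ has the same stabilizer as $P$. By Proposition \ref{trivial}, the cycles $t_pc(P)$ and $t_pc(P')$ vanish in $H_2$ of their respective threefolds. Here it matters that $t_p$ works at every level away from $p$, because $J'$ was chosen after $p$. Applying (\ref{push}) twice, we obtain
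\[
\AJ(t_pc(P),u_1)=\AJ(i_{J*}t_pc(P),\tilde u)=\AJ(i_{J'*}t_pc(P'),\tilde u)=\AJ(t_pc(P'),\res_{J'}\circ\tilde u).
\]
By the definition of $\cM_U$, the morphism $\res_{J'}\circ\tilde u$ takes values in $\cR_{J'}$.
\end{proof}

We now prove the theorems of Section 1.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{compact}, the cycles $z$ of Theorem \ref{main} are admissible. Proposition \ref{transfer} with $D'=B$, followed by Proposition \ref{typeB}, shows that $\AJ(z,u)\in\Heeg_B(A)$.

Conversely, by Proposition \ref{typeB} the space $\Heeg_B(A)$ is spanned by points coming from admissible classes on threefolds of type $B$. Its proof applies to any one group of that type, so we may take the group to be some $H_J$. Proposition \ref{transfer} with $D'={\rm M}_2(\Q)$ expresses these points by Shimura curves on Siegel threefolds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ladic}]
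All the varieties, cycles and maps above are defined over $\bQ$. So are the rational equivalences, because Chow groups over $\bQ$ inject into Chow groups over $\C$. The space $\cM_U$ is cut out by finitely many of its defining conditions, so $\cM_U\ot\Q_\ell$ is stable under an open subgroup of $\Gal(\bQ/\Q)$. The same proof therefore applies to $\AJ_\ell$, provided that we can lift $u$ at the two places where we used semisimplicity for this purpose.

The first place is in Proposition \ref{typeB}. By Faltings' theorems \cite{Fa}, a Galois equivariant map $H^1(A,\Q_\ell)(-1)\to\cN\ot\Q_\ell$ is a $\Q_\ell$-linear combination of maps $j_*\pr_1^*\phi^*$, as required.

The second place is in Proposition \ref{transfer}. Let $\overline Y$ be a smooth projective compactification of $Y_U$, and let $\overline\cM\subset H^3(\overline Y)$ be the inverse image of $\cM_U$. The polarization of $H^3(\overline Y)$ defined by an ample class is Galois equivariant over a number field, and it is non-degenerate on every Hodge substructure. The orthogonal complement in $\overline\cM$ of the kernel of $\overline\cM\to\res_J(\cM_U)$ is thus a Galois stable complement. This gives the lift $\tilde u$.
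\end{proof}

\begin{proof}[Proof of Theorem \ref{selmer}]
We use the Gross--Zagier formula in the form of Theorem 1.2 of \cite{YZZ2}. Let $\pi$ be a representation occurring in the Jacobians of the Shimura curves of $B$. Let $F\subset B$ be an imaginary quadratic field and $\chi$ a character of $\Gal(F^{\rm ab}/F)$. The formula implies that the $(\pi,\chi)$-components of the points with CM by $F$ are not all zero if and only if two conditions hold: the local toric functionals exist at all finite places, and the corresponding $L$-function over $F$ has a simple zero at the center. We also use Kolyvagin's theorem \cite{Ko} that an elliptic curve over $\Q$ of analytic rank at most one has Mordell--Weil rank equal to its analytic rank.

(i) By Theorem \ref{ladic}, $\Sel_B(E)$ is spanned by the traces to $\Q$ of the points of $\Heeg_B(E)$. So it lies in $E(\Q)\ot\Q_\ell$.

Suppose it is not zero. Then $\phi(x-\xi)$ has non-zero trace to $\Q$, for some point $x$ with CM by a field $F$ and some homomorphism $\phi$ over $\bQ$. Decompose $x-\xi$ under the Hecke algebra and $\Gal(F^{\rm ab}/F)$, on the canonical model. Evaluation of homomorphisms on points is Galois equivariant. So there is a non-zero $(\pi,\chi)$-component such that $\chi^{-1}$ occurs in the $\pi$-part of the space of homomorphisms to $E$. Let $V_\pi$ be the two-dimensional constituent of the Tate module attached to $\pi$. Then $V_\pi|_F\ot\chi^{-1}$ and $V_\ell E|_F$ have a common constituent, and the $L$-function of the former has a simple zero at the center.

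If $E$ does not have CM by $F$, then $V_\ell E|_F$ is absolutely irreducible. This $L$-function is then $L(s,E)L(s,E^F)$, where $E^F$ is the quadratic twist. If $E$ has CM by $F$, it is the product of $L(s,E)$ and another Hecke $L$-function. In both cases the second factor is entire, so ${\rm ord}_{s=1}L(s,E)\le1$. Since $E(\Q)$ is infinite, the order is one.

(ii) Let $\pi$ be the transfer to $B$ of the representation of $E$. For each prime $v$ ramified in $B$, there is a quadratic field $F_v\subset B_v$ such that $\pi_v$ has an $F_v^\times$-invariant vector (Waldspurger \cite{Wa}). Consider the imaginary quadratic fields $F$ which have these completions and split at the other bad primes of $E$. For such $F$, the local toric functionals with $\chi=1$ exist at all finite places. By the Tunnell--Saito theorem, the root number of $E$ over $F$ is $-1$. Hence $E^F$ has root number $+1$.

By Theorem B of Friedberg and Hoffstein \cite{FH}, one of these fields has $L(1,E^F)\ne0$. The Gross--Zagier formula then gives a parametrization of $E$ under which an $F^\times(\A_f)$-orbit of CM points sums to a non-zero element of $E(F)\ot\Q$. This orbit is a union of $F^1(\A_f)$-orbits, that is, of Heegner divisors on the connected components. So the element lies in $\Heeg_B(E)$. By Kolyvagin's theorem, $E(F)\ot\Q=E(\Q)\ot\Q$ and this space has dimension one. The assertions now follow from Theorems \ref{main} and \ref{ladic}.
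\end{proof}

\section{Some Remarks.}

The only special curves in $S$ which are not Shimura curves in our sense parametrize abelian surfaces isogenous to $E_0\times E'$, with $E_0$ a fixed CM elliptic curve. Such a curve is the image of $\{x\}\times X_2$ in a product of two open modular curves, where it is already homologically trivial. Its Abel--Jacobi image therefore factors through $\pr_{1*}j^*:H^3_c(S)\to H^1_c(X_1)(-1)$. This map vanishes on $\cE_B(S)$ by \cite{Sw}. So Theorems \ref{main}--\ref{selmer} remain true if $z$ runs over combinations of all special curves.

Theorem \ref{main} determines the span of the points over all the lifts attached to $B$. It does not say which forms $g$ contribute for a given $f$. Thus Theorem \ref{selmer}-(ii) shows that at least one non-generic lift carries a point of infinite order of $E$, without identifying the lift.

We finally explain why the method stops short of the Hodge conjecture. The maps $\res_J$ are algebraic, and so are the correspondences on the threefolds of type $B$. But the proof passes from $S$ to $Y_U$ by a section of $\res_J$, and we do not know that this section is algebraic. For Abel--Jacobi images this causes no difficulty, because Lemma \ref{move} is an equality of cycles.

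Theorem \ref{selmer}-(ii) does give a concrete alternative. Take $z$ and $u$ with $\AJ(z,u)\ne0$. If a multiple of $z$ is algebraically equivalent to zero, then a family joining it to zero is a correspondence from a curve to $S$ with non-zero component in $\cE_B(S)$. This would be a correspondence of the kind sought in \cite{Sw}. Otherwise $z$ has infinite order in the Griffiths group of $S$.

\begin{thebibliography}{99}
\bibitem{BLMM}N. Bergeron, Z. Li, J. Millson, and C. M{\oe}glin, The Noether--Lefschetz conjecture and generalizations. Invent. Math. 208 (2017), 501--552; arXiv:1412.3774.
\bibitem{BMM}N. Bergeron, J. Millson, and C. M{\oe}glin, The Hodge conjecture and arithmetic quotients of complex balls. Acta Math. 216 (2016), 1--125.
\bibitem{BDP}M. Bertolini, H. Darmon, and K. Prasanna, Chow--Heegner points on CM elliptic curves and values of $p$-adic $L$-functions. Int. Math. Res. Not. (2014), 745--793.
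\bibitem{Bo}R. Borcherds, The Gross--Kohnen--Zagier theorem in higher dimensions. Duke Math. J. 97 (1999), 219--233.
\bibitem{BBK}J. H. Bruinier, J. I. Burgos Gil, and U. K\"uhn, Borcherds products and arithmetic intersection theory on Hilbert modular surfaces. Duke Math. J. 139 (2007), 1--88.
\bibitem{Fa}G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. Invent. Math. 73 (1983), 349--366.
\bibitem{FH}S. Friedberg and J. Hoffstein, Nonvanishing theorems for automorphic $L$-functions on GL(2). Ann. of Math. 142 (1995), 385--423.
\bibitem{FM}J. Funke and J. Millson, Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms. Amer. J. Math. 128 (2006), 899--948.
\bibitem{GM}M. Goresky and R. MacPherson, Stratified Morse theory. Springer, 1988.
\bibitem{HK}M. Harris and S. Kudla, Arithmetic automorphic forms for the nonholomorphic discrete series of GSp(2). Duke Math. J. 66 (1992), 59--121.
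\bibitem{Ho}R. Howe, Transcending classical invariant theory. J. Amer. Math. Soc. 2 (1989), 535--552.
\bibitem{IP}A. Ichino and K. Prasanna, Hodge classes and the Jacquet--Langlands correspondence. Forum Math. Pi 11 (2023); arXiv:1806.10563.
\bibitem{Ja}U. Jannsen, Mixed motives and algebraic $K$-theory. Lecture Notes in Math. 1400, Springer, 1990.
\bibitem{Ko}V. A. Kolyvagin, Euler systems. The Grothendieck Festschrift II, Birkh\"auser, 1990, 435--483.
\bibitem{Ku1}S. Kudla, Algebraic cycles on Shimura varieties of orthogonal type. Duke Math. J. 86 (1997), 39--78.
\bibitem{Ku2}S. Kudla, Splitting metaplectic covers of dual reductive pairs. Israel J. Math. 87 (1994), 361--401.
\bibitem{KM1}S. Kudla and J. Millson, The theta correspondence and harmonic forms I. Math. Ann. 274 (1986), 353--378.
\bibitem{KM2}S. Kudla and J. Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables. Publ. Math. IH\'ES 71 (1990), 121--172.
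\bibitem{Le}F. Lemma, Algebraic cycles and residues of degree 8 $L$-functions of ${\rm GSp}(4)\times{\rm GL}(2)$. Int. Math. Res. Not. (2020).
\bibitem{OY}T. Okazaki and T. Yamauchi, Endoscopic lifts to the Siegel modular threefold related to Klein's cubic threefold. arXiv:1008.2052.
\bibitem{Ra}S. Rallis, Langlands' functoriality and the Weil representation. Amer. J. Math. 104 (1982), 469--515.
\bibitem{Ri}K. Ribet, Galois representations attached to eigenforms with Nebentypus. Lecture Notes in Math. 601, Springer, 1977, 17--51.
\bibitem{Ro}B. Roberts, Global $L$-packets for GSp(2) and theta lifts. Doc. Math. 6 (2001), 247--314.
\bibitem{Sw}N. Sweeting, Tate classes and endoscopy for ${\rm GSp}_4$ over totally real fields. arXiv:2211.10838.
\bibitem{Wa}J.-L. Waldspurger, Correspondances de Shimura et quaternions. Forum Math. 3 (1991), 219--307.
\bibitem{We1}R. Weissauer, Four dimensional Galois representations. Ast\'erisque 302 (2005), 67--150.
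\bibitem{We2}R. Weissauer, Endoscopy for GSp(4) and the cohomology of Siegel modular threefolds. Lecture Notes in Math. 1968, Springer, 2009.
\bibitem{YZZ1}X. Yuan, S.-W. Zhang, and W. Zhang, The Gross--Kohnen--Zagier theorem over totally real fields. Compositio Math. 145 (2009), 1147--1162.
\bibitem{YZZ2}X. Yuan, S.-W. Zhang, and W. Zhang, The Gross--Zagier formula on Shimura curves. Ann. of Math. Studies 184, Princeton University Press, 2013.
\end{thebibliography}

\end{document}
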